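\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\cl}{\operatorname{cl}}
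\newcommand{\HMF}{\mathrm{HMF}}
\newcommand{\KR}{\mathit{KR}}

\begin{document}

\title{Matrix factorizations and knot homology in types $D$ and $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2007, Khovanov and Rozansky proposed a categorification of the
$\so_{2N}$ Kauffman polynomial by matrix factorizations. They proved
invariance under the first two Reidemeister moves and conjectured
invariance under the third. We prove this conjecture, for their
potential and for its universal odd deformation.

As a consequence we categorify the Kauffman--Vogel spider, and obtain
a knot homology for $\so_{2N}$ computed by a finite complex of planar
resolutions. It has an involution whose graded trace is the
$\fsp_{2N-2}$ polynomial, it has spectral sequences to the type $A$
homologies, and it detects the unknot. The proof does not simplify the
complexes in the third move. We show instead that a sufficiently short
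complex of planar graphs is determined by its total factorization, in
which all crossings are virtual.
\end{abstract}

\maketitle

\section{Introduction}

The homological invariants of knots attached to $\fsl_N$ now form a
single theory. Mackaay and Webster \cite{MW}, completing work of many
authors, showed that the constructions from matrix factorizations,
foams, category $\mathcal O$, the affine Grassmannian and tensor
product algebras all agree. The first two of these
\cite{KR08,QR} are elementary. One resolves the crossings of a diagram
into planar graphs, attaches a graded vector space to each graph, and
assembles these spaces into a finite complex. Most computations and
applications use this description. Mackaay and Webster raise the
problem of finding its analogue for other Lie algebras whose spiders
are understood. Outside type $A$, the following was available.
\begin{itemize}
\item Webster \cite{Web} defined a homology for every simple Lie
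  algebra and every representation, using derived functors between
  categories of modules. It has proved very hard to compute.
\item Aganagic has developed a theory for minuscule representations
  based on mirror symmetry; see \cite{Aga}.
\item Bodish, Elias and Rose \cite{BER} approached the spin
  representation of $\so_{2n+1}$ through an involution on colored
  $\fsl_{2n}$ homology.
\item Gukov and Walcher \cite{GW} predicted that the vector
  representation of $\so_{2N}$ is governed by the potential
  $xy^2+x^{2N-1}$. Khovanov and Rozansky \cite{KR07} then attached a
  complex of matrix factorizations of this potential to each tangle
  diagram. They proved invariance under the first two Reidemeister
  moves and conjectured invariance under the third.
\end{itemize}
The last construction is the direct analogue of the elementary type
$A$ theories. To our knowledge, the conjecture needed to make it a
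link invariant has remained open. We prove it here.

Fix $N\geq 2$. We work with the universal odd deformation of
$xy^2+x^{2N-1}$, over a graded polynomial ring $R$ in $N$ variables.
Setting these variables to zero recovers the complex of \cite{KR07},
up to grading conventions.

\begin{itheorem}\label{thmA}
The Khovanov--Rozansky complex $C(D)$ of an unoriented tangle diagram
is invariant up to homotopy under the second and third Reidemeister
moves. The first move changes it by a grading shift.
\end{itheorem}

The terms of $C(D)$ are attached to planar graphs with four-valent
vertices. These graphs form the spider of Kauffman and Vogel
\cite{KV}, and Theorem \ref{thmA} lets us categorify it. Besides the
usual grading $q$, we keep track of a $\Z/2$-grading $\tau$, which
records the symmetry $y\mapsto -y$.

\begin{itheorem}\label{thmB}
The relations of the Kauffman--Vogel spider lift to isomorphisms of
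matrix factorizations. The homology of the factorization of any closed
planar graph is a free $R$-module, concentrated in even parity, whose
graded rank is the Kauffman--Vogel polynomial of the graph.

Consequently each oriented link $L$ has a finite dimensional homology
$H_N(L)$ whose graded Euler characteristic is the Kauffman polynomial
at $a=\tau q^{2N-1}$. For $\tau=1$ this is the $\so_{2N}$ polynomial of
$L$, and for $\tau=-1$ it is the $\fsp_{2N-2}$ polynomial.
\end{itheorem}

The type $C$ statement is of the same kind as the type $B$ results of
\cite{BER}, from which we borrowed the idea of keeping track of an
involution. Our last theorem relates $H_N$ to the homologies compared
in \cite{MW}. Relations of this sort were predicted in \cite{GW}. Write
$\KR_n$ for $\fsl_n$ homology with complex coefficients.

\begin{itheorem}\label{thmC}
Let $N=N_1+\dots+N_k$ with all $N_i\geq1$. There is a spectral sequence
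from $H_N(L)\otimes\C$ to
\[
\bigoplus\ \KR_{N_1}(L_1)\otimes\dots\otimes \KR_{N_k}(L_k),
\]
where the sum is over all ways of orienting the components of $L$ and
distributing them among sublinks $L_1,\dots,L_k$. In particular, a knot
$K$ is trivial if and only if $\dim H_N(K)=2N$.
\end{itheorem}

Here is the idea behind Theorem \ref{thmA}. If we collapse the complex
of a crossing to a single matrix factorization, we get the
factorization of a virtual crossing. Virtual crossings satisfy the
third Reidemeister move for trivial reasons. The obstructions to
lifting this fact to complexes lie in the negative cohomology of a
$\Hom$ complex. When the complexes have only three terms, one
obstruction vanishes by parity. The other lies in a torsion-free
$R$-module, so it can be computed for a generic potential, where the
theory is semisimple. The comparison with permutations is in the spirit
of Rouquier \cite{Rou} and Libedinsky--Williamson \cite{LW}, and the use
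of a generic potential goes back to Lee \cite{Lee} and Gornik
\cite{Gor}.

We expect that $H_N$ agrees with Webster's homology for the vector
representation of $\so_{2N}$, but we do not prove this. Nor do we give
a presentation of the morphisms between graphs by generators and
relations.

Section \ref{sec:background} collects what we need about the Kauffman
polynomial and matrix factorizations. In Section \ref{sec:graphs} we
construct the four-valent vertex and remove curls and digons. The
vertex, its symmetry and the first two Reidemeister moves are due to
Khovanov and Rozansky. We reprove what we use, because we need it for
the deformed potential. Section \ref{sec:lifting} contains the lifting
argument, and Section \ref{sec:knots} proves the three theorems.

\section{Background}\label{sec:background}

\subsection{The Kauffman polynomial and planar graphs}\label{sec:KV}

Put $h=2N-2$, let $\tau^2=1$, and let $[n]=(q^n-q^{-n})/(q-q^{-1})$.

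A \textbf{graph} will mean a graph in a disk whose interior vertices
are four-valent; arcs and circles without vertices are allowed. A
\textbf{diagram} may have crossings as well as vertices. On two strands
we have the identity $\one$, the cup-cap $E$, the vertex $X$, the
crossings $\sigma^{\pm1}$, and the virtual crossing $P$. We write
stacking as a product, and use subscripts for positions on three
strands.

The Kauffman polynomial \cite{Kau}, in its Dubrovnik form, is the
regular isotopy invariant with
$\sigma-\sigma^{-1}=(q-q^{-1})(\one-E)$ in which a positive curl
contributes $a$ and a circle contributes $1+(a-a^{-1})/(q-q^{-1})$. We
take $a=\tau q^{h+1}$. Kauffman and Vogel \cite{KV} extend it to graphs
by the rule $\sigma=q\one-X+q^{-1}E$. Put
\[
\delta=\tau[h+1]+1,\qquad \nu=\tau[h]+[2],\qquad \mu=\tau[h-1]+1 .
\]
Then a circle equals $\delta$, a vertex with two adjacent legs joined
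equals $\nu$ times an arc, and
\begin{gather}
XX=[2]X+\mu E,\label{eq:digon}\\
\begin{split}\label{eq:triangle}
X_1X_2X_1+X_2+X_1E_2+E_2X_1&+\tau[h-2]E_2\\
=X_2X_1X_2+X_1&+X_2E_1+E_1X_2+\tau[h-2]E_1.
\end{split}
\end{gather}
These relations evaluate every closed graph, by the following lemma.

\begin{lemma}[\cite{KV,Car}]\label{lem:reduce}
A connected four-valent graph in the sphere with at least one vertex
can be changed, by moves $X_1X_2X_1\leftrightarrow X_2X_1X_2$, into a
graph with a face having one or two sides.
\end{lemma}

If there are $v\leq5$ vertices, no moves are needed. Indeed, there are
$v+2$ faces with $4v$ sides in all, and $4v<3(v+2)$.

\subsection{Matrix factorizations}\label{sec:MF}

Let $R=\Q[p,c_0,\dots,c_{N-2}]$ and
\[
W(x,y)=xy^2+py+f(x),\qquad f(x)=x^{2N-1}+\sum_{i=0}^{N-2}c_ix^{2i+1}.
\]
We give $x,y,p,c_i$ the degrees $q^2$, $\tau q^h$, $\tau q^{h+2}$,
$q^{2h-4i}$, so that $W$ has degree $q^{2h+2}$. Writing $z=(x,y)$, we
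have $W(-z)=-W(z)$. The Jacobi ring
$A=R[x,y]/(\partial_xW,\partial_yW)$ is free over $R$ with basis
$1,x,\dots,x^h,y$.

For a finite set $B$ of boundary points, let $S_B=R[z_b:b\in B]$ and
$W_B=\sum_bW(z_b)$. A \textbf{factorization} is a free graded
$S_B$-module with a decomposition into even and odd parts, and an odd
endomorphism of degree $q^{h+1}$ whose square is $W_B$. Let $\HMF_B$ be
the homotopy category of those factorizations which are homotopy
equivalent to ones of finite rank. We write $\cong$ for isomorphism in
$\HMF_B$.

We write $\Hom(M,M')$ for the homology of the complex of all maps. It
is a graded $R$-module with an even and an odd part, and morphisms in
$\HMF_B$ are its even elements of trivial degree. We call it
\textbf{even} if its odd part is zero. The parity shift is denoted
$\Pi$. For a Laurent polynomial $g$ in $q,\tau$ with nonnegative
coefficients, $gM$ is the corresponding sum of copies of $M$ with
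degrees raised. A \textbf{shift} of $M$ means $q^i\tau^jM$; it does not
involve $\Pi$.

We use the following standard facts.

\smallskip\noindent\emph{Convolutions.} The category $\HMF_B$ is
triangulated, with $M[1]=q^{-h-1}\Pi M$, and it is Krull--Schmidt. We
write $\langle M_0\to M_1\to M_2\rangle$ for a factorization on
$M_0\oplus M_1\oplus M_2$ with block triangular differential, in which
$M_2$ is a subobject and $M_0$ a quotient. The arrows are the blocks
next to the diagonal. We use the same notation with two terms.

\smallskip\noindent\emph{Stabilization.} For $B\neq\emptyset$, a
finitely generated graded $S_B/(W_B)$-module determines an object of
$\HMF_B$. Its underlying module is the sum of the terms of any finite
free resolution over $S_B$. Short exact sequences give exact triangles
\cite{Eis,Orl}.

\smallskip\noindent\emph{Gluing.} Disjoint union corresponds to tensor
product over $R$. To join boundary points $b$ and $b'$, we set
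$z_{b'}=-z_b$ and regard $z_b$ as an internal variable. This preserves
our categories \cite{KR08,DM}. The partial derivatives of $W$ in the
variables of any edge, internal or not, act null-homotopically. Thus
each oriented edge gives an action of $A$.

\smallskip\noindent\emph{Duality.} Taking the dual of a finite rank
factorization and negating all the variables defines a contravariant
equivalence $\D$ of $\HMF_B$. It commutes with gluing up to a shift.
This follows from the theorem of Carqueville and Murfet \cite{CM} that
factorizations, viewed as $1$-morphisms between potentials, have
adjoints given by their duals. No change of parity occurs, since each
point carries two variables.

\subsection{Arcs and saddles}

The factorization $I$ of an arc with ends $b,b'$ is the stabilization
of the quotient by the two components of $z_b+z_{b'}$. It is a Koszul
factorization, and it is the unit for gluing. Joining its two ends
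gives the Koszul complex of $\partial_xW,\partial_yW$. Hence the circle
is the even module
\[
\bigcirc\cong\tau q^{-h}A\cong\delta R .
\]
Since a Koszul factorization is self-dual up to a shift, there is a
natural isomorphism
\begin{equation}\label{eq:adj}
\Hom(I\otimes M',M)\cong\tau q^h\Hom(M',M_{bb'}),
\end{equation}
where $M_{bb'}$ is $M$ with the two ends of $I$ joined. In particular
$\End(I)=A$ is even.

Now take four points $1,2,3,4$ in cyclic order. For $j\in\{2,3,4\}$ let
$I_j$ be the product of two arcs, one of which connects $1$ to $j$. If
$1,2$ are at the bottom, then
\[
I_2=E,\qquad I_3=P,\qquad I_4=\one .
\]
Let $\cl_j$ be the operation of joining $1$ to $j$. Then
$\cl_jI_j=\bigcirc I$, and $\cl_jI_k\cong I$ for $k\neq j$.

By \eqref{eq:adj}, $\End(I_j)=A\otimes A$ and
$\Hom(I_j,I_k)\cong\tau q^hA$ for $j\neq k$. Both are even. The second
is a cyclic module over $\End(I_j)$. Its generator, of degree
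$\tau q^h$, is the \textbf{saddle} $s_{jk}$. It is unique up to a
scalar.

\begin{lemma}\label{lem:saddle}
Let $j\neq k$. Then $\cl_j(s_{jk})$ is split surjective and
$\cl_j(s_{kj})$ is split injective. Composition with a saddle gives a
surjection $\End(I_j)\to\Hom(I_j,I_k)$ and an injection
$\Hom(I_j,I_k)\to\End(I_j)$.
\end{lemma}
\begin{proof}
The surjection restates that $s_{jk}$ is a generator. By
\eqref{eq:adj}, it says that the identity of $I\cong\cl_jI_k$ lifts
through $\cl_j(s_{jk})$. Applying $\D$, which takes saddles to saddles,
we see that $\cl_j(s_{kj})$ is split injective. The injection follows
from this by \eqref{eq:adj}.
\end{proof}

\section{Graph factorizations}\label{sec:graphs}

\subsection{The four-valent vertex}

Khovanov and Rozansky define the vertex as a convolution of two
saddles. We obtain it from a module, which makes its symmetry evident.

\begin{proposition}\label{prop:vertex}
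For $\{j,k\}=\{2,4\}$ there is a convolution
\[
X_{jk}=\langle q^{-1}I_j\to\tau\Pi I_3\to qI_k\rangle
\]
whose arrows are saddles. It is unique up to an isomorphism preserving
the filtration. Moreover $X_{24}\cong X_{42}$.
\end{proposition}
\begin{proof}
Given the two saddles, a convolution is determined by a null-homotopy
of their composite. Two null-homotopies differ by a cycle representing
an odd element of $\Hom(I_j,I_k)$, and this module is even. This proves
uniqueness.

Let $S'$ be the quotient of $S_B$ by $\sum x_i$ and $\sum y_i$. It is a
polynomial ring over $R$ in $u_i=x_1+x_i$ and $v_i=y_1+y_i$, for
$i=2,3,4$. In $S'$ we have $\sum x_i^3=3u_2u_3u_4$, and polarizing
gives $\sum x_iy_i^2=u_2v_3v_4+v_2u_3v_4+v_2v_3u_4$. Since $f$ is odd,
$\sum f(x_i)=g\,u_2u_3u_4$ for some polynomial $g$. Thus in $S'$
\[
W_B=v_3\beta+u_3\alpha,\qquad
\beta=u_2v_4+v_2u_4,\qquad \alpha=v_2v_4+g\,u_2u_4 .
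\]
In the domain $T=S'/(\beta)$ consider the ideals
\[
J=(u_2,u_4),\qquad J'=u_2u_3(u_4,v_4)=u_4u_3(u_2,v_2).
\]
The two expressions for $J'$ agree because $u_2v_4=-v_2u_4$. They show
that $u_3\alpha J\subset J'$, so $W_B$ kills $J/J'$. They also show
that $J/J'$ is symmetric in the indices $2$ and $4$.

The chain $J\supset(u_2)\supset(u_2u_3)\supset J'$ has successive
quotients
\[
q^2\,T/(u_2,v_2),\qquad q^2\,T/(u_3),\qquad q^4\,T/(u_4,v_4).
\]
The outer two stabilize to $q^2I_2$ and $q^4I_4$. The Koszul
factorizations of $S'/(u_3,\beta)$ and $S'/(u_3,v_3)$ differ by
exchanging the two factors of the term $v_3\beta$. So $T/(u_3)$
stabilizes to $q\tau\Pi I_3$. Hence $q^{-3}J/J'$ stabilizes to a
convolution with the same three terms as $X_{24}$. By degree, its two
arrows are scalar multiples of saddles.

It remains to show that these scalars are nonzero. The dimension of the
homology of $M\otimes_{S_B}\Q$ is a homotopy invariant of a
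factorization $M$, and it equals $16$ for each $I_i$. So it would be
$32$ for one of the two-step subquotients if the corresponding scalar
vanished. These subquotients come from the modules $J/(u_2u_3)$ and
$T/u_3(u_4,v_4)$. Each of the ideals $J$ and $(u_4,v_4)$ is the
cokernel of a $2\times2$ matrix over $S'$ with determinant $\beta$. By
taking mapping cones, both modules have free resolutions of total rank
$6$ over $S'$, and so of total rank $24$ over $S_B$. Since $24<32$, the
scalars are nonzero.

Thus $q^{-3}J/J'$ stabilizes to $X_{24}$, and by symmetry also to
$X_{42}$.
\end{proof}

We write $X$ for this object. Up to isomorphism it is invariant under
the symmetries of the square. The dual of a convolution of saddles is
again one, so $\D X$ is a shift of $X$. For $\{j,k\}=\{2,4\}$ we have
the inclusion and the projection
\[
\iota\colon qI_k\to X_{jk},\qquad \pi\colon X_{jk}\to q^{-1}I_j ,
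\]
and $\D$ exchanges maps of these two kinds.

\begin{definition}
The factorization of a graph is obtained by gluing one copy of $X$ for
each vertex, and copies of $I$ for the remaining arcs and circles. We
denote it by the same symbol as the graph. If $\Gamma$ is closed, its
\textbf{state space} $H(\Gamma)$ is the homology of this factorization.
\end{definition}

The definition also makes sense for graphs with virtual crossings. The
result depends only on the abstract graph with the cyclic orders at its
vertices, because $I$ is a unit. If $\Gamma$ and $\Gamma'$ have the
same boundary, duality gives, up to a shift,
\begin{equation}\label{eq:hom}
\Hom(\Gamma,\Gamma')\cong H(\bar\Gamma\cup\Gamma'),
\end{equation}
where $\bar\Gamma\cup\Gamma'$ is the closed graph in the sphere made
from $\Gamma'$ and the reflection of $\Gamma$.

\subsection{Curls}

For $\{j,k\}=\{2,4\}$ consider the complex, in cohomological degrees
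$-1,0,1$,
\begin{equation}\label{eq:crossing}
C_{jk}=\bigl[\,qI_k\xrightarrow{\ \iota\ }X_{jk}
\xrightarrow{\ \pi\ }q^{-1}I_j\,\bigr].
\end{equation}
We write $\simeq$ for homotopy equivalence of complexes over $\HMF_B$.

\begin{lemma}\label{lem:curl}
We have $\cl_jX\cong\nu I\cong\cl_kX$. Moreover:
\begin{enumerate}
\item $\cl_j(\iota)$ is split injective, and
  $\cl_jC_{jk}\simeq\tau q^{-h-1}I$, placed in degree $1$;
\item $\cl_k(\pi)$ is split surjective, and
  $\cl_kC_{jk}\simeq\tau q^{h+1}I$, placed in degree $-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\cl_jX_{jk}=\langle q^{-1}\delta I\to\tau\Pi I\to qI\rangle$.
By Lemma \ref{lem:saddle}, the first arrow cancels the middle term
against a summand $\tau q^{-h-1}I$ of the first term. What remains is
an extension of $(q^{-1}\delta-\tau q^{-h-1})I$ by $qI$. It splits
because $\End(I)$ is even. Under this splitting $\cl_j(\iota)$ is the
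inclusion of $qI$, and $\cl_j(\pi)$ maps the other summand
isomorphically onto a complement of $\tau q^{-h-1}I$. Since
$q^{-1}\delta-\tau q^{-h-1}+q=\nu$, this gives (1) and the formula for
$\cl_jX$.

In $\cl_kX_{jk}=\langle q^{-1}I\to\tau\Pi I\to q\delta I\rangle$ the
second arrow cancels the middle term against a summand
$\tau q^{h+1}I$. The same argument with arrows reversed gives the rest.
\end{proof}

\begin{corollary}\label{cor:even}
The modules $\Hom(\one,X)$, $\Hom(E,X)$ and $\End(X)$ are even.
\end{corollary}
\begin{proof}
The first two are even by \eqref{eq:adj} and Lemma \ref{lem:curl}.
Apply $\Hom(P,-)$ to the two saddles in $X$. By Lemma \ref{lem:saddle},
the first resulting map is injective and the second is surjective. So
only the middle term contributes to $\Hom(P,X)$, and $\Hom(\Pi P,X)$ is
even. As $X$ is filtered by shifts of $E$, $\Pi P$ and $\one$, the
module $\End(X)$ is even.
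\end{proof}

\subsection{Digons}

\begin{proposition}\label{prop:digon}
We have $XX\cong[2]X\oplus\mu E$. The map $qX\to XX$ induced by
$\iota\colon q\one\to X$ on either factor is split injective. The map
$XX\to q^{-1}X$ induced by $\pi\colon X\to q^{-1}\one$ on either factor
is split surjective.
\end{proposition}
\begin{proof}
Put
\[
Q=\langle q^{-1}E\to\tau\Pi P\rangle,\qquad
Y=\langle q^{-1}\tau\Pi P\to\one\rangle .
\]
These are a quotient of $X_{24}$ and a subobject of $q^{-1}X_{24}$. So
there are exact triangles
\begin{equation}\label{eq:two}
qX\to XX\to QX\to qX[1],\qquad
Y\to q^{-1}X\to q^{-2}E\xrightarrow{\ \kappa_0\ }Y[1].
\end{equation}
We will show that $QX\cong q^{-1}X\oplus\mu E$.

By Lemma \ref{lem:saddle}, putting a cap on $Q$ gives a sum of shifts
of the cap. Together with \eqref{eq:adj} and Lemma \ref{lem:curl}, this
shows that $\Hom(E,QX)$ is even.

We have $QX=\langle q^{-1}EX\to\tau\Pi PX\rangle$, and $EX\cong\nu E$.
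For the second term we use the model $X_{42}$. Since $PP\cong\one$ and
$PE\cong E$, we get
\[
\tau\Pi PX\cong\langle q^{-1}\tau\Pi P\to\one\to q\tau\Pi E\rangle ,
\]
and the arrows are again saddles. Thus $QX$ is filtered with subobject
$q\tau\Pi E$, middle term $Y$, and quotient $q^{-1}\nu E$. The
inclusion of the subobject is an odd element of $\Hom(E,QX)$, hence
zero. Its cone $Z$ therefore satisfies
\begin{equation}\label{eq:Z}
Z\cong QX\oplus\tau q^{-h}E .
\end{equation}
In particular $\Hom(E,Z)$ is even. We also have an exact triangle
\[
Y\to Z\to q^{-1}\nu E\xrightarrow{\ \kappa\ }Y[1].
\]

Since $\Hom(E,Z)$ is even, every morphism from a shift of $E$ to $Y[1]$
factors through $\kappa$. Since $\Hom(E,X)$ is even, it also factors
through $\kappa_0$. Write $\kappa_0=\kappa\phi$ and
$\kappa=\kappa_0\psi$. Then $\psi\phi$ is an endomorphism of $q^{-2}E$
of trivial degree, so it is a scalar. The map $\kappa_0$ is nonzero,
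because it projects to a saddle, and therefore $\psi\phi=1$. So
$q^{-1}\nu E=q^{-2}E\oplus\ker\psi$ and $\kappa=(\kappa_0,0)$. Hence
\[
Z\cong q^{-1}X\oplus(q^{-1}\nu-q^{-2})E .
\]
Now $q^{-1}\nu-q^{-2}=\mu+\tau q^{-h}$. Comparing with \eqref{eq:Z} and
using Krull--Schmidt gives $QX\cong q^{-1}X\oplus\mu E$.

By Corollary \ref{cor:even}, the map $QX\to qX[1]$ in \eqref{eq:two}
vanishes. This gives the decomposition of $XX$ and the split injection
for one factor. The remaining assertions follow by reflecting and by
applying $\D$.
\end{proof}

\begin{corollary}\label{cor:five}
If $\Gamma$ and $\Gamma'$ have at most five vertices in total, then
$\Hom(\Gamma,\Gamma')$ is even and free over $R$.
\end{corollary}
\begin{proof}
Use \eqref{eq:hom}. By the remark after Lemma \ref{lem:reduce}, every
component of the closed graph is a circle or has a curl or a digon.
Lemma \ref{lem:curl} and Proposition \ref{prop:digon} reduce the number
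of vertices, and we conclude by induction.
\end{proof}

\section{Lifting from virtual crossings}\label{sec:lifting}

\subsection{Total factorizations}

In \eqref{eq:crossing} the composite $\pi\iota$ is zero on the nose. We
call a bounded complex of factorizations with this property
\textbf{strict}.

\begin{definition}[\cite{KR07}]
Put $C(\sigma)=C_{24}$ and $C(\sigma^{-1})=C_{42}$, that is,
\[
C(\sigma)=[\,q\one\to X\to q^{-1}E\,],\qquad
C(\sigma^{-1})=[\,qE\to X\to q^{-1}\one\,].
\]
For a diagram $D$, let $C(D)$ be the strict complex obtained by gluing
these complexes and the factorizations of the vertices and arcs.
\end{definition}

Rotating $C(\sigma)$ by a quarter turn gives $C(\sigma^{-1})$, so the
definition is invariant under planar isotopy.

A strict complex $C$ has a \textbf{total factorization}
$\Tot C=\bigoplus_i\Pi^iq^{i(h+1)}C^i$, whose differential is the sum,
with the usual signs, of the internal and external ones. The operation
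$\Tot$ commutes with gluing. In $\Tot C_{jk}$ the two outer terms
cancel against their copies inside $X_{jk}$, leaving $\tau\Pi P$. So if
$D$ has $c$ crossings, and $D^{\mathrm{virt}}$ is the graph obtained by
making all of them virtual, then
\begin{equation}\label{eq:virt}
\Tot C(D)\cong(\tau\Pi)^c\,D^{\mathrm{virt}} .
\end{equation}

For complexes $C,C'$ over $\HMF_B$, let $\Ext^j(C,C')$ be the $j$th
cohomology of the complex $\bigoplus_i\Hom(C^i,C'^{\,i+\bullet})$. It
has an even and an odd part, and it depends only on the homotopy types
of $C$ and $C'$.

\begin{lemma}\label{lem:lift}
Let $C,C'$ be strict complexes. Suppose that for all
$F,F'\in\{C,C'\}$, the module $\Ext^j(F,F')$ is zero for $j\leq-2$ and
even for $j=-1$. If $\Tot C\cong\Tot C'$, then $C\simeq C'$.
\end{lemma}
\begin{proof}
The complex of all maps $\Tot F\to\Tot F'$ is a double complex. Its
$j$th column consists of the maps $F^i\to F'^{\,i+j}$, and only
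finitely many columns are nonzero. Take homology first with respect to
the internal differential. The resulting spectral sequence converges to
$\Hom(\Tot F,\Tot F')$, and the $j$th column of its second page is
$\Ext^j(F,F')$. An element of internal parity $\epsilon$ in column $j$
has total parity $\epsilon+j$.

By hypothesis, the second page has nothing of even total parity in the
negative columns. So every morphism $\Tot F\to\Tot F'$ is represented
by a cycle $\phi=\phi_0+\phi_1+\cdots$, with $\phi_j$ in column $j$.
The leading term $\phi_0$ is a chain map $F\to F'$ over $\HMF_B$.

The differentials into column $0$ on the second and later pages start
in columns $j\leq-2$, so they vanish. Hence the class of $\phi_0$ in
$\Ext^0(F,F')$ depends only on the class of $\phi$. Taking leading
terms respects composition and identities. It therefore sends inverse
isomorphisms between $\Tot C$ and $\Tot C'$ to inverse homotopy
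equivalences between $C$ and $C'$.
\end{proof}

\subsection{The generic potential}

Let $\Bbbk$ be an algebraic closure of the fraction field of $R$. In
this subsection we extend scalars to $\Bbbk$, forget the gradings $q$
and $\tau$, and split idempotents.

Since $p\neq0$, the critical points of $W$ are given by
\begin{equation}\label{eq:crit}
y=-\frac{p}{2x},\qquad x^2f'(x)+\frac{p^2}{4}=0 .
\end{equation}
The second equation is a generic even polynomial of degree $2N$. So
there are $2N$ distinct critical points, forming $N$ pairs $\pm z$, and
$A\otimes\Bbbk=\Bbbk^{2N}$. We label the critical points by the vectors
$\pm\epsilon_1,\dots,\pm\epsilon_N$ in $\Z^N$, with its standard inner
product.

\begin{definition}
A \textbf{coloring} of a diagram assigns one of the vectors
$\pm\epsilon_i$ to each oriented edge, so that reversing an edge
negates its color, colors continue straight across each crossing, and
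the incoming colors at each vertex sum to zero. A crossing
$\sigma^{\pm1}$ whose strands, oriented upward, have colors $e,e'$
contributes $\mp\langle e,e'\rangle$. The sum of these contributions is
the \textbf{degree} of the coloring.
\end{definition}

\begin{lemma}\label{lem:generic}
Over $\Bbbk$, the complex $C(D)$ is homotopy equivalent to a direct sum
indexed by the colorings of $D$. The summand of a coloring is
concentrated in the degree of that coloring. There are no maps between
summands whose boundary colors differ.
\end{lemma}
\begin{proof}
The idempotents of $A\otimes\Bbbk$, acting at every edge, decompose
$C(D)$ according to all assignments of colors to edges. Each summand is
glued from summands of the local pieces. Maps commute with the boundary
variables, which gives the last assertion. So it suffices to consider a
single vertex or crossing.

Fix four incoming colors. The corresponding summand of $I_j$ is nonzero
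exactly when each arc of $I_j$ joins opposite colors, and then its
endomorphism ring is $\Bbbk$. We say in this case that $I_j$ is
present. At most two of the $I_j$ are present, since no color is its
own negative. If none is present, the summand of $X$ is zero. This
gives the condition at vertices.

If $I_j$ and $I_k$ are both present, then $s_{kj}s_{jk}$ and
$s_{jk}s_{kj}$ are nonzero on these summands, by the injectivity in
Lemma \ref{lem:saddle}. So the saddles between them are isomorphisms.

Now consider $C(\sigma)$. If $P$ is absent, then
$q\one\to X\to q^{-1}E$ is part of an exact triangle. Its third map is
an odd element of $\Hom(E,\one)$ and so vanishes. Thus the complex is
contractible. If $P$ is present, the colors continue straight across;
call them $e,e'$, with the strands oriented upward. There are three
cases.
\begin{itemize}
\item If $e\neq\pm e'$, only $P$ is present, and the complex is
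  $\Pi P$ in degree $0$.
\item If $e=e'$, then $\one$ is present and $E$ is absent. Hence $X$ is
  the cone of an isomorphism, and the complex is $\one$ in degree $-1$.
\item If $e=-e'$, then in the same way the complex is $E$ in degree $1$.
\end{itemize}
The crossing $\sigma^{-1}$ is obtained by exchanging $\one$ and $E$.
\end{proof}

\subsection{Short diagrams}

\begin{definition}
A diagram $D$ is \textbf{short} if $C(D)$ is homotopy equivalent to a
complex $C^{-1}\to C^0\to C^1$ in which each term is a summand of a sum
of shifts of planar graphs, and these graphs have at most three
vertices for $C^0$ and at most two for $C^{\pm1}$.
\end{definition}

\begin{theorem}\label{thm:short}
Let $D$ and $D'$ be short diagrams with the same boundary. Assume that
\begin{enumerate}
\item $D^{\mathrm{virt}}\cong D'^{\,\mathrm{virt}}$, and the numbers of
  crossings of $D$ and $D'$ have the same parity;
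\item any two colorings of $D$ or $D'$ with the same boundary colors
  have the same degree.
\end{enumerate}
Then $C(D)\simeq C(D')$.
\end{theorem}
\begin{proof}
By (1) and \eqref{eq:virt}, the total factorizations are isomorphic. We
check the hypotheses of Lemma \ref{lem:lift}. Let $F$ and $F'$ each be
the three-term model of $C(D)$ or of $C(D')$.

If $i>i'$, at least one of $i,i'$ is nonzero. So $\Hom(F^i,F'^{\,i'})$
is even and torsion-free over $R$, by Corollary \ref{cor:five}. It
follows that $\Ext^{-1}(F,F')$ is even. Clearly $\Ext^j(F,F')=0$ for
$j<-2$. Finally, $\Ext^{-2}(F,F')$ is a submodule of
$\Hom(F^1,F'^{\,-1})$, and so is torsion-free. By (2) and Lemma
\ref{lem:generic}, it vanishes after extending scalars to $\Bbbk$.
Therefore it is zero.
\end{proof}

\section{Knot homology}\label{sec:knots}

\subsection{Reidemeister moves}

We now prove Theorem \ref{thmA}. Equivalences of complexes are
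preserved by gluing, so it is enough to treat the local moves. The
first move is Lemma \ref{lem:curl}: a positive curl multiplies the
complex by $\tau q^{h+1}$ and lowers cohomological degree by one, and a
negative curl does the opposite.

\begin{proposition}\label{prop:R2}
We have $C(\sigma\sigma^{-1})\simeq\one\simeq C(\sigma^{-1}\sigma)$.
\end{proposition}
\begin{proof}
The two diagrams differ by a rotation, so we consider the first. Its
complex lies in degrees $-2,\dots,2$. Omitting shifts, the term in
degree $-2$ is $\one E$, and its differential has a component
$\one E\to XE$. The term in degree $2$ is $E\one$, and the differential
into it has a component $EX\to E\one$. By Lemma \ref{lem:curl} the
first of these maps is split injective and the second is split
surjective. Cancelling them shows that the diagram is short. Its
virtual graph is $\one$, and all its colorings have degree $0$. Apply
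Theorem \ref{thm:short}.
\end{proof}

The main step is to slide a strand past a vertex.

\begin{proposition}\label{prop:slide}
We have $C(\sigma_1X_2\sigma_1^{-1})\simeq C(\sigma_2^{-1}X_1\sigma_2)$.
\end{proposition}
\begin{proof}
Both complexes lie in degrees $-2,\dots,2$. The graphs in degree $0$
have at most three vertices, and those in degrees $\pm1$ have two. In
the first complex, the differentials at the two ends have components
\[
\one\, X_2E_1\to X_1X_2E_1,\qquad E_1X_2X_1\to E_1X_2\,\one ,
\]
again omitting shifts. In the second they have components
\[
E_2X_1\one\to E_2X_1X_2,\qquad X_2X_1E_2\to\one\, X_1E_2 .
\]
In each of the four graphs with two vertices, the vertices bound a
digon. The maps are planar isotopic to those of Proposition
\ref{prop:digon}, tensored with an arc. So in each pair the first map
is split injective and the second is split surjective. Hence both
diagrams are short.

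The two virtual graphs agree. Each consists of an arc joining the two
middle boundary points, and a vertex attached to the other four in
their cyclic order.

Orient all boundary points upward, and let the colors be $b_1,b_2,b_3$
at the bottom and $t_1,t_2,t_3$ at the top. In either diagram these
determine the coloring, and we must have $b_2=t_2=e$, say, and
$b_1+b_3=t_1+t_3$. The degrees in the two diagrams are
\[
\langle e,b_1\rangle-\langle e,t_1\rangle
\qquad\text{and}\qquad
\langle e,t_3\rangle-\langle e,b_3\rangle ,
\]
which are equal. Apply Theorem \ref{thm:short}.
\end{proof}

\begin{proposition}\label{prop:R3}
We have $C(\sigma_2\sigma_1\sigma_2)\simeq C(\sigma_1\sigma_2\sigma_1)$.
\end{proposition}
\begin{proof}
Let $\gamma=\sigma_2\sigma_1$. By Proposition \ref{prop:R2}, we have
$C(\gamma\gamma^{-1})\simeq\one$ and
$C(\gamma E_2\gamma^{-1})\simeq E_1$; for the latter, slide the cup and
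the cap past the remaining strand. By Propositions \ref{prop:slide} and
\ref{prop:R2}, we have $C(\gamma X_2\gamma^{-1})\simeq X_1$.

Filter $C(\gamma\sigma_2\gamma^{-1})$ by the three terms of its middle
crossing. The three subquotients are homotopy equivalent to $q\one$,
$X_1$ and $q^{-1}E_1$, placed in degrees $-1,0,1$. The complex is an
iterated cone of these, so it is homotopy equivalent to a complex with
these three terms. Thus $\gamma\sigma_2\gamma^{-1}$ is short.

The diagram $\sigma_1$ is also short, and it represents the same braid.
So the two diagrams have the same virtual graph and the same parity of
crossings. The signed number of crossings between any two strands is
also the same, which gives condition (2) of Theorem \ref{thm:short}.
Hence $C(\gamma\sigma_2\gamma^{-1})\simeq C(\sigma_1)$. Compose with
$\gamma$ and use Proposition \ref{prop:R2}.
\end{proof}

Every version of the third move follows from this one and the second
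move. All the equivalences are $R$-linear, so they persist when the
parameters are specialized, in particular to zero. This proves Theorem
\ref{thmA}.

\subsection{The spider and the Euler characteristic}

We turn to Theorem \ref{thmB}. The circle, curl and digon relations
were lifted in Sections \ref{sec:background} and \ref{sec:graphs}.

Homotopy equivalent complexes have the same Euler characteristic in the
split Grothendieck group of $\HMF_B$. Expanding and removing curls and
digons, the first complex in Proposition \ref{prop:slide} has class
\begin{align*}
&(X_1-q-q^{-1}E_1)\,X_2\,(X_1-qE_1-q^{-1})\\
&\qquad=X_1X_2X_1+X_2-X_2E_1-E_1X_2-\tau[h-2]E_1
 -qX_2X_1-q^{-1}X_1X_2 .
\end{align*}
Here we used $\nu-[2]\mu=-\tau[h-2]$. In the same way, the second has
class
\[
X_2X_1X_2+X_1-X_1E_2-E_2X_1-\tau[h-2]E_2-qX_2X_1-q^{-1}X_1X_2 .
\]
Equating these gives \eqref{eq:triangle} in the split Grothendieck
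group. By Krull--Schmidt, the direct sums on the two sides of
\eqref{eq:triangle} are isomorphic.

\begin{proposition}\label{prop:state}
For every closed planar graph $\Gamma$, the state space $H(\Gamma)$ is
even and free over $R$. Its graded rank is the Kauffman--Vogel
polynomial of $\Gamma$.
\end{proposition}
\begin{proof}
We show by induction on the number of vertices that the factorization
of $\Gamma$ is isomorphic to a sum of shifts of $R$. This property
passes to direct summands and disjoint unions, and it holds for a
circle. In the lift of \eqref{eq:triangle}, all terms except
$X_1X_2X_1$ and $X_2X_1X_2$ have fewer than three vertices. So, by the
inductive hypothesis, the property is unaffected by the moves of Lemma
\ref{lem:reduce}. We may therefore assume that there is a curl or a
digon, and remove it. The graded rank satisfies all the relations of
Section \ref{sec:KV}, and these determine it.
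\end{proof}

By \eqref{eq:hom}, the same description applies, up to a shift, to
$\Hom(\Gamma,\Gamma')$ for any two planar graphs with the same
boundary.

\begin{definition}
Let $D$ be a diagram of an oriented link $L$, with writhe $w$. Replace
each term of $C(D)$ by its homology, multiply by $(\tau q^{h+1})^{-w}$,
and raise cohomological degree by $w$. Call the resulting complex of
free graded $R$-modules $C_N(L)$. Let $H_N(L)$ be the cohomology of
$C_N(L)\otimes_R\Q$.
\end{definition}

By Theorem \ref{thmA}, the homotopy type of $C_N(L)$ is a link
invariant. By Proposition \ref{prop:state}, $H_N(L)$ is finite
dimensional, and it is the homology obtained directly from the
undeformed potential, as in \cite{KR07}.

Each crossing contributes $-(q\one-X+q^{-1}E)$ to the Euler
characteristic. The signs are cancelled by the shift in cohomological
degree, since $w$ has the same parity as the number of crossings. So
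the Euler characteristic of $H_N(L)$ is $a^{-w}$ times the Kauffman
polynomial of $D$, with $a=\tau q^{2N-1}$. The values $a=q^{2N-1}$ and
$a=-q^{2N-1}$ give the quantum invariants for the vector
representations of $\so_{2N}$ and $\fsp_{2N-2}$, up to the usual sign
conventions. This proves Theorem \ref{thmB}.

\subsection{Comparison with type $A$}

Finally we prove Theorem \ref{thmC}. The argument is modeled on the
decomposition of deformed $\fsl_N$ homology \cite{Gor,RW}.

Choose nonzero complex numbers $a_1,\dots,a_k$ with distinct squares,
and a homomorphism $R\to\C$ for which
\[
x^2f'(x)+\frac{p^2}4=(2N-1)\prod_i(x^2-a_i^2)^{N_i}.
\]
The complex $C_N(L)\otimes_R\C$ is filtered by $q$-degree, and its
associated graded computes $H_N(L)\otimes\C$. This gives the spectral
sequence. We must identify its limit, and for this we ignore gradings.

By \eqref{eq:crit}, the critical points are $\pm w_1,\dots,\pm w_k$,
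where $w_i$ has first coordinate $a_i$. Completing the square,
\[
W=x\Bigl(y+\frac{p}{2x}\Bigr)^2+f(x)-\frac{p^2}{4x},
\]
and the derivative of $f(x)-p^2/4x$ vanishes to order $N_i$ at $a_i$.
So near $w_i$ there are formal coordinates in which
$W=\mathrm{const}+\xi^{N_i+1}+\eta^2$. Near $-w_i$ we use the
coordinates obtained from these by $z\mapsto-z$.

Each state space is a finite dimensional module over the ring of all
edge variables, supported where every edge is at a critical point. So
the complex is the direct sum of its completions at the assignments of
critical points to oriented edges. As in the proof of Lemma
\ref{lem:generic}, a crossing is contractible unless the critical
points continue straight across it. The surviving assignments are thus
the choices of an index $i$ and an orientation for each component,
namely the orientation in which it is labeled $+w_i$. These index the
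summands in Theorem \ref{thmC}. Fix one of them.

At a crossing between components with different indices, the
completions of $\one$ and $E$ are contractible. So the crossing becomes
virtual. Hence the summand is the tensor product of the completed
complexes of the sublinks $L_1,\dots,L_k$.

At a crossing of $L_i$, draw both strands pointing upward. Then $E$ is
contractible, because $w_i\neq-w_i$. The completions of $C(\sigma)$ and
$C(\sigma^{-1})$ are therefore
\begin{equation}\label{eq:typeA}
\bigl[\,\one\to\langle\Pi P\to\one\rangle\,\bigr]
\qquad\text{and}\qquad
\bigl[\,\langle\one\to\Pi P\rangle\to\one\,\bigr].
\end{equation}
In the coordinates $\xi,\eta$, each of $\one$ and $P$ is the tensor
product of the corresponding factorizations for the potentials
$\xi^{N_i+1}$ and $\eta^2$. A saddle generates a cyclic $\Hom$ module,
so up to an automorphism it is the tensor product of the two
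one-variable saddles. For $\eta^2$ the saddle is an odd isomorphism.
For $\xi^{N_i+1}$, the cones of the saddles are the wide edge of
\cite{KR08}, and \eqref{eq:typeA} gives the two crossing complexes of
$\fsl_{N_i}$ homology; see \cite{KR07}.

So, up to parity, each crossing of $L_i$ contributes its $\fsl_{N_i}$
complex tensored with a virtual crossing for $\eta^2$. The factors for
$\eta^2$ glue to a union of circles, whose homology is one dimensional.
The remaining factor computes $\KR_{N_i}(L_i)$. This identifies the
limit of the spectral sequence.

For a knot $K$, take $N_1=2$ and all other $N_i=1$. Since $\KR_1(K)$ is
one dimensional and $\KR_2$ is Khovanov homology, we get
\[
\dim H_N(K)\geq 2\dim\KR_2(K)+2(N-2).
\]
If $K$ is nontrivial, then $\dim\KR_2(K)>2$ by the theorem of
Kronheimer and Mrowka \cite{KM}, so $\dim H_N(K)>2N$. The unknot has
$\dim H_N=\operatorname{rank}A=2N$. This completes the proof of Theorem
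\ref{thmC}.

\end{document}
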